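# Figure eight bubbles are bounding cochains: the Bottman–Wehrheim conjecture in the exact case

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct the moduli spaces of figure eight bubbles and prove a gluing theorem for them. For exact Lagrangian correspondences in general position, we show that the mod 2 count of rigid figure eights is a bounding cochain on the immersed geometric composition. For thin strips, the quilted Floer differential equals the immersed Floer differential deformed by this cochain. The main tool is a Calderón–Zygmund inequality that is uniform in the strip width.

## 1. Introduction

Let $L_{01}\subset M_0^-\times M_1$ and $L_{12}\subset M_1^-\times M_2$ be Lagrangian correspondences. Wehrheim and Woodward [WW1] proved that quilted Floer cohomology is unchanged when the pair is replaced by $L_{01}\circ L_{12}$, assuming monotonicity and an *embedded* composition. Their proof shrinks the $M_1$-strip, and their hypotheses exclude figure eight bubbles. A generic composition is only immersed. Bottman and Wehrheim [BW1] conjectured that the count of figure eights is then a bounding cochain $b$, and that
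$$HF(\dots,L_{01},L_{12},\dots)\cong HF(\dots,(L_{01}\circ L_{12},b),\dots).$$

The best previous results are as follows.

* Bottman [B] proved width-independent $H^k$ estimates and removal of the figure eight singularity.
* Bottman and Wehrheim proved convergence modulo bubbling [BW1]. They later built finite-dimensional reductions for strip shrinking in the absence of bubbles [BW2].
* Fukaya [F] obtained a bounding cochain on the composition for general closed manifolds, building on Lekili and Lipyanskiy [LL]. Gao [G1] treated the wrapped case. These cochains come from an algebraic argument. Fukaya records their description by figure eights as a conjecture.
* Figure eights in particular geometries are studied in [CHKK, G2, Z].

We supply the Fredholm theory, transversality, bubble-tree compactness and gluing of figure eights. We deduce the conjecture over $\mathbb Z/2$ for embedded exact correspondences in general position (Theorem A). We do not treat non-exact manifolds, immersed inputs with their own bounding cochains, signs, or the conjectural $A_\infty$-bifunctor of [BW1].

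The key observation is that, in suitable Darboux charts, the boundary conditions of the thin strip decouple from those of the neighbouring patch. All the coupling moves into the almost complex structure, which we treat as merely bounded and measurable. Bojarski's argument for the Beltrami equation [Bo] then gives an $L^p$ estimate, for some $p>2$, that does not depend on the width.

## 2. Setting and results

### Data

Let $N$ be a finite-type Liouville manifold of dimension $2n>0$. A *datum* $(X,Z,\Lambda)$ consists of:

* a finite-type Liouville manifold $X$ of dimension $2m\ge0$;
* an exact Lagrangian $Z\subset X$, compact or conical at infinity;
* a compact exact Lagrangian $\Lambda\subset P:=X\times N$.

Both Lagrangians are embedded. Put $W=Z\times N$ and $L=\Lambda\cap W$, and let $\pi:P\to N$ be the projection. The main example is
$$X=M_1\times M_1^-,\quad Z=\Delta_{M_1},\quad N=M_0^-\times M_2,\quad \Lambda=L_{01}\times L_{12},\tag{1}$$
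for which $\pi(L)=L_{01}\circ L_{12}$. Longer sequences of correspondences fold into a datum in the same way. When $X$ is a point, a datum is an embedded Lagrangian in $N$.

We also allow one noncompact $\Lambda$, the *generating family case*. Here $N=T^*Q$ with $Q$ closed, $X=\mathbb C^m$ and $Z=\mathbb R^m$. The Lagrangian $\Lambda$ is the graph of $dF$, where $F:\mathbb R^m\times Q\to\mathbb R$ is a nonzero linear function on $\mathbb R^m$ outside a compact set.

Let $f_\Lambda,f_Z$ be primitives of the Liouville forms, and put $f=f_\Lambda-f_Z$ on $L$. We assume *general position*:

* $\Lambda\pitchfork W$, so that $\pi:L\to N$ is an exact Lagrangian immersion;
* this immersion has only transverse double points;
* $f$ separates the two preimages of each double point.

A *corner* is an ordered pair $a=(a_-,a_+)$ of distinct points of $L$ with the same image. It is *positive* if $\ell(a):=f(a_+)-f(a_-)>0$. Positive corners are the Reeb chords of the Legendrian lift of $L$.

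We also fix a second datum $(X',Z',\Lambda')$. We assume that $L'$ meets $L$ transversely in $N$, away from the double points of both. The intersection points are called *generators*.

### Quilts

Write $z=s+it$, $\mathbb H=\{t\ge0\}$ and $S=\mathbb R\times[0,1]$. Choose the following compatible almost complex structures, denoted collectively by $\mathbf J$:

* $J_N$ and $J_X$, of contact type at infinity, with $J_X=i$ in the generating family case;
* $J_\tau$ on $P$ for $\tau\in[0,1]$, equal to $J_X\oplus J_N$ for $\tau\ge\frac12$ and outside a compact set;
* the corresponding structures for the second datum;
* $J^N_t$ on $N$, equal to $J_N$ for $t\notin(\frac13,\frac23)$ and outside a compact set.

For $\delta\geq0$, call $\{0\le t\le\delta\}$ the *collar*. A *$\delta$-quilt* on a domain in $\mathbb H$ is a map $v$ to $N$ together with a map $u$ from the collar to $X$. We write $w=(u,v)$ on the collar and $w=v$ elsewhere, and require
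$$w(s,0)\in\Lambda,\qquad w(s,\delta)\in W.$$
It is *holomorphic* if $\partial_sw+J\partial_tw=0$, where $J=J_{t/\delta}$ on the collar and $J=J_N$ elsewhere. Its energy is $E=\frac12\int|dw|^2$. A holomorphic $0$-quilt is a $J_N$-holomorphic map with a lift of its boundary to $L$.

On $S$ we use the first datum along $t=0$ and, via $z\mapsto i-z$, the second along $t=1$. We take $\delta\le\frac1{10}$ and use $J^N_t$ off the collars. Local arguments are written for the lower boundary.

We consider four kinds of nonconstant finite-energy holomorphic quilts. Each is required to converge to a positive corner at its boundary punctures and at $\infty\in\mathbb H$, and to generators at the ends of $S$. At a corner, $a_-$ is the limit along the left collar and $a_+$ along the right. The corner at $\infty$ is the *output*.

| Object | Width and domain | Group | Expected dimension $d$ |
|---|---|---|---|
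| figure eight | $1$; $\mathbb H$ | translations | $\operatorname{ind}-1$ |
| disc | $0$; $\mathbb H$ with $k\ge0$ boundary punctures | $z\mapsto c+rz$ | $\operatorname{ind}+k-2$ |
| punctured strip | $0$; $S$ with $k\ge0$ boundary punctures | translations | $\operatorname{ind}+k-1$ |
| $\delta$-strip | $\delta>0$; $S$ | translations | $\operatorname{ind}-1$ |

Here $\operatorname{ind}$ is the index of the linearized operator with the punctures fixed. An object is *rigid* if $d=0$. It is *regular* if the linearization, with the punctures allowed to move, is onto. Objects are counted modulo their group.

In example (1), with $J_\tau$ split, our figure eights are exactly those of [B, BW1], via
$$u=(w_1(s,t-1),w_1(s,1-t)),\qquad v=(w_0(s,-1-t),w_2(s,1+t)).$$
Letting $J_\tau$ be non-split is our perturbation scheme. We call $\mathbf J$ *regular* if all figure eights are regular, and so are all discs and punctured strips with $d\le1$.

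### Results

**Theorem A.** *Regular $\mathbf J$ exist. For every regular $\mathbf J$ the following hold.*

1. *The figure eights with output $a$, modulo translation, form a manifold of local dimension $d$. Finitely many are rigid. Let $b(a)\in\mathbb Z/2$ be their number.*

2. *The cochain $b$ satisfies the Maurer–Cartan equation. That is, if $n(a;a_1,\dots,a_k)$ counts rigid discs, then for every positive corner $a$,*
$$\sum_{k\ge0}\ \sum_{a_1,\dots,a_k}n(a;a_1,\dots,a_k)\,b(a_1)\cdots b(a_k)=0 .$$

3. *For all small $\delta>0$ there are no $\delta$-strips with $d<0$, and the rigid ones are regular. They are in bijection, preserving the generators at the ends, with rigid punctured strips carrying a rigid figure eight with matching output at each puncture. Hence*
$$\partial_\delta=\partial^{\,b,b'}$$
*on the $\mathbb Z/2$-vector space spanned by the generators. Here $\partial_\delta$ counts rigid $\delta$-strips, and $\partial^{\,b,b'}$ counts rigid punctured strips weighted by $b$ and $b'$ at the punctures.*

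Part 2 says that $b$ is an augmentation of the Chekanov–Eliashberg algebra. Equivalently, it is a bounding cochain supported on positive corners, and $\partial^{\,b,b'}$ is the immersed Floer differential [AJ, CDGG]. In particular, $b\neq0$ whenever $n(a;\,)\ne0$ for some $a$.

For compact correspondences and fixed $\delta$, the map $\partial_\delta$ is the quilted Floer differential. Its cohomology is independent of the widths and almost complex structures by the usual continuation maps [WW2]. Taking (1) and $\Lambda'=L_0\times L_2$ gives the conjectured isomorphism.

**Corollary B.** *For compact exact $L_0,L_{01},L_{12},L_2$ in general position in Liouville manifolds,*
$$HF(L_0,L_{01},L_{12},L_2)\cong HF(L_0,(L_{01}\circ L_{12},b),L_2),$$
*where $b$ is the count of rigid figure eights.*

**Corollary C.** *In every dimension, a linear-at-infinity generating family for a chord-generic Legendrian in $J^1Q$ determines an ungraded $\mathbb Z/2$-augmentation by counting figure eights.*

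Combinatorial constructions in dimensions one and two are given in [FR, RuS].

### Classical input

At each double point and each generator, fix a Darboux chart $\varphi$ of $N$ taking the two branches to $\mathbb R^n$ and $i\mathbb R^n$. We use the standard Fredholm theory of ordinary punctured discs, including additivity of the index under gluing [S, §11]. We also use two facts about $0$-quilts.

* For generic $J_N$ that is standard in the double point charts, discs with $d\le1$ are regular [EES, Proposition 2.3].
* For generic $J^N_t$, punctured strips are regular. When these regularity conditions hold, there are finitely many rigid discs and rigid punctured strips [FHS; EES; CDGG, §4].

All our holomorphic quilts lie in a compact set independent of $\delta$. Indeed, where the radial coordinate of $v$ is large, it is subharmonic and there are no boundary points. Where the radial coordinate of $u$ is large, it is subharmonic and has zero normal derivative along $Z$. In the generating family case, apply the maximum principle instead to the components of $\pm\operatorname{Im}u$, which are bounded on the boundary. Then apply it to those of $\pm\operatorname{Re}u$, which have zero normal derivative where they are large. We work in this compact set from now on.

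## 3. The uniform estimate

**Lemma 1.** *Every point of $P$ has a Darboux chart $\Phi=(\Phi',\Phi''):U\to\mathbb C^m\times\mathbb C^n$, together with a Darboux chart $\varphi$ of $N$ around $\pi(U)$, such that*
$$\Phi(\Lambda\cap U)\subset i\mathbb R^m\times\mathbb R^n,\qquad \Phi(W\cap U)\subset\mathbb R^m\times\mathbb C^n,\qquad \Phi''=\varphi\circ\pi\ \text{ on }W\cap U.$$
*At a point of $L$, the chart $\varphi$ can be any Darboux chart taking the corresponding branch to $\mathbb R^n$.*

*Proof.* Away from $W$, straighten $\Lambda$. Away from $\Lambda$, use a product chart straightening $Z$.

At a point of $L$, take product coordinates $(x'+iy',x''+iy'')$ in which $Z=\{y'=0\}$ and the branch is $\{y''=0\}$. A tangent vector to $\Lambda$ with $dy'=0$ is tangent to $L$, and $x''$ is a coordinate system on $L$. So $(y',x'')$ are coordinates on $\Lambda$. The form $x'dy'-y''dx''$ is closed on $\Lambda$, so it equals $d\Theta(y',x'')$ there. Moreover $\partial_{x''}\Theta(0,x'')=0$. The symplectomorphism
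$$\Phi=(x'-\partial_{y'}\Theta,\ y',\ x'',\ y''+\partial_{x''}\Theta)$$
has the required properties. ∎

Fix a finite atlas of such charts, with bounded images and derivatives. Include the *corner charts*: these are the charts at the two points over a double point or generator, built from the fixed $\varphi$. For one of the two, $i\mathbb R^n$ replaces $\mathbb R^n$.

In a chart, a quilt becomes a *model map* $\xi=(\xi',\xi'')$, given by $\Phi\circ w$ on the collar and $\varphi\circ v$ elsewhere. Thus $\xi'$ is defined on the collar, $\xi''$ is defined and continuous everywhere, and
$$\xi'(s,0)\in i\mathbb R^m,\qquad \xi'(s,\delta)\in\mathbb R^m,\qquad\xi''(s,0)\in\mathbb R^n .$$
Norms of $\xi'$ are taken over the collar. The equation becomes
$$\bar\partial_J\xi:=\partial_s\xi+J(z)\partial_t\xi=0.$$
Here $J(z)$ is a compatible complex structure on $\mathbb C^{m+n}$, or on $\mathbb C^n$ off the collar. It lies in a fixed closed ball $\mathcal K$ about $i$ in the symmetric space of such structures.

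**Lemma 2.** *There are $p>2$ and $C$ with the following property, where $\alpha=1-2/p$. For every $\delta\ge0$, every measurable $J$ with values in $\mathcal K$, and every compactly supported $W^{1,p}$ model map,*
$$\|d\xi\|_{L^q}\le C\|\bar\partial_J\xi\|_{L^q}\quad(q=2,p),$$
$$[\xi]_{C^\alpha}\le C\|d\xi\|_{L^p},\qquad \sup|\xi'|\le C\delta^\alpha\|d\xi\|_{L^p}.$$

*Proof.* Put $\bar\partial=\partial_s+i\partial_t$ and $\partial=\partial_s-i\partial_t$. Then
$$|\partial\xi|^2-|\bar\partial\xi|^2=4\omega_0(\partial_s\xi,\partial_t\xi).\tag{2}$$
Where $\bar\partial_J\xi=0$, the right side is at least $c|d\xi|^2$. There we get $|\bar\partial\xi|\le\kappa_0|\partial\xi|$, with $\kappa_0<1$ depending only on $\mathcal K$. In general, replacing $\partial_s\xi$ by $-J\partial_t\xi$ gives
$$|\bar\partial\xi|\le\kappa_0|\partial\xi|+2|\bar\partial_J\xi|.\tag{3}$$

Compactly supported vector-valued functions on $\mathbb C$ satisfy $\|\partial g\|_q\le B_q\|\bar\partial g\|_q$. Here $B_2=1$, and $B_q\to1$ as $q\to2$, by the Calderón–Zygmund and Riesz–Thorin theorems.

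Schwarz reflection preserves $|\partial g|$ and $|\bar\partial g|$, so the same inequality holds for $\xi''$. It also holds for $\xi'$. To see this, reflect $\xi'$ repeatedly to a $4\delta$-periodic function of $t$, cut off at $|t|\sim T$, divide by $T^{1/q}$, and let $T\to\infty$. Hence
$$\|\partial\xi\|_q\le2^{1/2-1/q}B_q\|\bar\partial\xi\|_q .$$
Choose $p>2$ with $\kappa_02^{1/2-1/p}B_p<1$. Then (3) gives the first estimate.

Morrey's inequality bounds $[\xi'']_{C^\alpha}$. On $\delta$-squares it bounds the Hölder quotients of $\xi'$ at distances at most $\delta$. The real and imaginary parts of $\xi'$ vanish on opposite sides of such a square, which gives the bound on $\sup|\xi'|$. That bound controls the Hölder quotients at larger distances. ∎

## 4. Compactness

Put $\operatorname{osc}_Uw=\operatorname{diam}v(U)+\operatorname{diam}u(U\cap\text{collar})$. Balls are intersected with the domain. On $S$ they are taken small enough to meet at most one collar.

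Fix $\eta_0$ so that a quilt with oscillation at most $\eta_0$ on a ball lies in one chart there. For holomorphic $w$, Lemma 2 and a cutoff give
$$\operatorname{osc}_{B_{2r}}w\le\eta_0\quad\Longrightarrow\quad r^\alpha\|dw\|_{L^p(B_r)}+r^\alpha[w]_{C^\alpha(B_r)}\le C.\tag{4}$$

**Lemma 3.** *Let $w^\nu$ be holomorphic quilts of arbitrary widths. If $E(w^\nu;B_{2r^\nu})\to0$, then $\operatorname{osc}_{B_{r^\nu}}w^\nu\to0$.*

*Proof.* Rescale so that $r^\nu=1$. Let $\varrho^\nu(z)$ be the supremum of the radii $r\le\frac14$ with $\operatorname{osc}_{B_r(z)}w^\nu\le\eta_0$.

Suppose first that $\varrho^\nu$ is bounded below on $B_{3/2}$. By (4) the maps are equicontinuous, and their derivatives tend to zero in $L^2$. So the oscillations of $v^\nu$, and of $\xi''$ in each chart, tend to zero. The same holds for $\xi'$ if the widths are bounded below. If the widths tend to zero, then $\xi'\to0$ by Lemma 2. This proves the first case.

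Otherwise $\varrho^\nu(z^\nu)\to0$ for some $z^\nu\in B_{3/2}$, along a subsequence. If some point within $10\varrho^\nu(z^\nu)$ of $z^\nu$ has less than half this value of $\varrho^\nu$, move $z^\nu$ there. The process stops because $\varrho^\nu$ is locally bounded below, and the total displacement tends to zero. The first case now applies to the balls of radius $2\varrho^\nu(z^\nu)$ about $z^\nu$. But the oscillation on these balls exceeds $\eta_0$, a contradiction. ∎

In particular, there is $\hbar>0$ such that energy at most $\hbar$ on $B_{4r}$ implies the bounds (4).

### Types

Consider a half-circle $|z-c|=r$ with $c\in\mathbb R$ and $r\ge4\delta$. Suppose the energy on $\{r/2\le|z-c|\le2r\}$ is at most $\varepsilon$. By Lemma 3, the pair $(w(c-r),w(c+r))$ is close to
$$L\times_NL=\{\text{diagonal}\}\sqcup\{\text{corners}\},$$
uniformly as $\varepsilon\to0$.

So for $\varepsilon\le\varepsilon_0$, with $\varepsilon_0<\hbar$ fixed, the half-circle has a *type*, which is either a corner or the diagonal. The type is locally constant in $r$. If it is a corner, then $w$ is close to that corner near the whole half-circle, uniformly as $\varepsilon\to0$. In the same way, a vertical segment in $S$ with little energy nearby has a generator as its type.

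Put $\ell(\text{diagonal})=0$. For a region bounded by such half-circles,
$$E=\ell(\text{outer type})-\sum\ell(\text{inner types})+o(1)\qquad(\varepsilon\to0).\tag{5}$$
To see this, adjust the radii so that the images of the arcs have length $O(\sqrt\varepsilon)$, and apply Stokes' theorem. On $S$, the outer term is replaced by the difference of $f-f'$ at the right and left types.

**Lemma 4.** *Let $w^\nu$ be holomorphic $\delta^\nu$-quilts of bounded energy on domains exhausting $\mathbb H$ or $S$. Assume that $\delta^\nu\to0$, or that $\delta^\nu=1$ on $\mathbb H$. Then a subsequence converges locally uniformly, off a finite set $\Gamma$, to a holomorphic quilt. The energy measures converge to that of the limit plus masses at $\Gamma$.*

*If $\delta^\nu=1$, then $\Gamma=\emptyset$. If $\delta^\nu\to0$, then each point of $\Gamma$ lies on the boundary, the limit converges there to a positive corner $a$, and the mass is $\ell(a)$.*

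When $\delta^\nu\to0$, convergence on the collar means uniform convergence to the boundary lift.

*Proof.* Pass to a limit of the energy measures, and let $\Gamma$ be the set of atoms of mass at least $\hbar$. Off $\Gamma$, (4) gives a locally uniform limit. Convergence is smooth in the interior by standard elliptic theory.

If $\delta^\nu\to0$, then in each chart $\xi'\to0$ and the limit of $\xi''$ has real boundary values. So the limit is a holomorphic $0$-quilt. Since $p>2$, (4) also prevents energy from accumulating along the boundary off $\Gamma$.

Consider a point of $\Gamma$ that is interior, or any point of $\Gamma$ when $\delta^\nu=1$. It is surrounded by small circles with short images, and each of these meets at most one edge of the collar. Exactness and Stokes' theorem show that its mass is zero, a contradiction.

At a boundary point with $\delta^\nu\to0$, formula (5) shows that the mass is $\ell$ of the type of the limit on small half-circles. The mass is positive, so this type is a positive corner. ∎

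### Configurations

A *configuration* is a finite tree of components. Its root is a figure eight, a disc, or a chain of punctured strips with matching ends. At each boundary puncture of each component, a disc or figure eight with matching output is attached.

A sequence of quilts $w^\nu$, not necessarily holomorphic, *converges* to the configuration if there are affine maps $g^\nu_\gamma$, one for each component $w_\gamma$, with two properties.

* The quilts $w^\nu\circ g^\nu_\gamma$ converge to $w_\gamma$ locally uniformly off the punctures. Their widths equal $1$ if $w_\gamma$ is a figure eight, and tend to $0$ otherwise.
* Remove small neighbourhoods of the ends from all components. The complement of the images of what remains is a union of necks, one for each edge or free end. On each neck $w^\nu$ is close to the corresponding corner or generator. The distance tends to zero when first $\nu\to\infty$ and then the neighbourhoods shrink.

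**Theorem 5.** *Every sequence of figure eights with fixed output has a subsequence converging to a configuration. So does every sequence of $\delta^\nu$-strips with $\delta^\nu\to0$.*

*Proof.* We use soft rescaling, as in [MS, §4.7]. Let $z_0\in\Gamma$ have corner $a$. Choose a half-disc $B$ about $z_0$ that contains no other point of $\Gamma$ and on which the limit has energy less than $\varepsilon_0$. Let $r^\nu\ge\delta^\nu$ be minimal such that, for some $c^\nu\in\mathbb R$,
$$E(w^\nu;B\setminus B_{r^\nu}(c^\nu))\le\varepsilon_0.$$
Then $r^\nu\to0$ and $c^\nu\to z_0$. Pass to a subsequence. If $\delta^\nu/r^\nu$ is bounded below, rescale by $c^\nu+\delta^\nu z$. Otherwise rescale by $c^\nu+r^\nu z$. Let $w_1$ be the limit given by Lemma 4.

All half-circles about $c^\nu$, from radius $4r^\nu$ up to a fixed small radius, have the same type. This type is $a$, so $w_1$ has output $a$. By (5), the energy of $w_1$ plus its masses equals $\ell(a)$, which is the mass at $z_0$. No energy is therefore left on the connecting neck, and $w^\nu$ is close to $a$ there.

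In the first case $w_1$ is a figure eight. In the second case we claim that $w_1$ is nonconstant. If it were constant, consecutive punctures would carry opposite corners, and these cannot both be positive. So it would have exactly one puncture, carrying all the mass. A half-disc of radius $r^\nu/2$ about the corresponding point would contradict minimality.

Thus $w_1$ is a disc, and its masses are smaller than $\ell(a)$. Repeat the construction at its punctures. The process ends because $\ell$ takes finitely many values.

For a sequence of figure eights, start with the same construction for $B=\mathbb H$.

For strips, the energy is bounded by (5). Choose a maximal family of sequences $s_j^\nu$ whose mutual distances diverge and for which the energy on $\{|s-s_j^\nu|\le1\}$ is at least $\varepsilon_0$. The family is nonempty by (5). Apply Lemma 4 to the translates. Each limit is nonconstant, because a constant strip has no punctures and so carries no energy. Between and beyond these regions the type is constant, so by (5) the limits match and no energy is lost. Now treat their punctures as above. ∎

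## 5. Linear theory

### Norms

Fix a positive Lipschitz *scale function* $\rho$ on each domain. Take $\rho=1+|z|$ for figure eights and $\rho=1$ for $\delta$-strips. For discs and punctured strips, take $\rho=|z-z_j|$ near each puncture $z_j$, and $\rho=|z|$ or $\rho=1$, respectively, near infinity. Define
$$\|g\|=\|g\|_{L^2}+\|\rho^\alpha g\|_{L^p},\qquad\|\xi\|_1=\|\nabla\xi\|+\|\xi/\rho\|.$$
The norms $\|dw\|$ and $\|\xi\|_1$ are unchanged when $z$, $\delta$ and $\rho$ are rescaled together.

A *neck* is a half-annulus of inner radius at least $4\delta$ on which $\rho$ is comparable to the radius, or a rectangle in $S$ on which $\rho$ is comparable to $1$. Necks may be infinite.

**Lemma 6.** *Let $\xi$ be compactly supported in a neck and satisfy the model boundary conditions of the corner charts. Then $\|\xi\|_1\le C\|\bar\partial_J\xi\|$, with $C$ independent of $\delta$ and of the length of the neck.*

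*Proof.* All the boundary conditions are linear Lagrangians, so the integral of (2) vanishes. Then (3) gives $\|d\xi\|_2\le C\|\bar\partial_J\xi\|_2$.

Each cross-section of the neck has $\xi''\in\mathbb R^n$ at one end and $\xi''\in i\mathbb R^n$ at the other. Likewise $\xi'$ satisfies transverse conditions at the two ends of each vertical segment of the collar. The one-dimensional Poincaré inequality gives $\|\xi/\rho\|_2\le C\|d\xi\|_2$.

Apply Lemma 2 with cutoffs on a cover of bounded overlap by balls of radius comparable to $\rho$. This gives
$$\|\rho^\alpha d\xi\|_p\le C\big(\|\bar\partial_J\xi\|+\|\rho^{-2/p}\xi\|_p\big),\qquad\sup|\xi|\le C\|\xi\|_1.$$
Finally $\|\rho^{-2/p}\xi\|_p\le(\sup|\xi|)^\alpha\|\xi/\rho\|_2^{2/p}$, and Young's inequality finishes the proof. ∎

Apply Lemma 6 to cutoffs of a holomorphic quilt, written in the corner charts on one of its ends. The right side stays bounded as the support grows. So the chart expression has finite $\|\cdot\|_1$-norm, and in particular $\|dw\|<\infty$.

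### An exponential map independent of the width

Choose a torsion-free connection $\nabla^N$ for which all branches of $L$ and $L'$ are totally geodesic. Choose a torsion-free connection on $P$ for which $\Lambda$ and $W$ are totally geodesic and $\pi|_W$ is affine.

These conditions are preserved by partitions of unity, so local existence suffices. Near $W$, use Lemma 1 to identify $U$ with an open subset of $\mathbb C^m\times N$, and take the flat connection plus $\nabla^N$. Elsewhere take the flat connection of a chart. Related constructions appear in [WW1, B].

A *section* along $w$ is a section of $w^*TP$ on the collar and of $v^*TN$ off it. It is tangent to $\Lambda$ at $t=0$. At $t=\delta$ it is tangent to $W$, and its two parts match under $d\pi$. The quilts uniformly close to $w$ are exactly the maps $\exp_w\xi$ with $\xi$ uniformly small.

Let $\mathcal F_w(\xi)$ be the Cauchy–Riemann expression of $\exp_w\xi$, parallel transported back to $w$. Let $D_w=d\mathcal F_w(0)$, acting from sections of finite $\|\cdot\|_1$-norm to those of finite $\|\cdot\|$-norm. In a chart,
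$$\nabla\xi=d\xi+O(|dw||\xi|),\qquad D_w\xi=\bar\partial_J\xi+O(|dw||\xi|).\tag{6}$$

Consider a family of quilts with uniformly Lipschitz scale functions. Call it *controlled* if $\|dw\|$ is bounded and, for some fixed $\kappa>0$, the oscillation on every ball $B_{\kappa\rho(z)}(z)$ is at most $\eta_0$.

**Lemma 7.** *In a controlled family, $\sup|\xi|\le C\|\xi\|_1$. Moreover there is $\varepsilon_1>0$ with the following property. Suppose the domain is covered, with overlaps of fixed size at scale $\rho$, by*

* *boundedly many necks on which $w$ lies in corner charts and $\|dw\|\le\varepsilon_1$, and*
* *a set $T$ contained in boundedly many balls $B_{\kappa\rho(z)}(z)$.*

*Then*
$$\|\xi\|_1\le C\big(\|D_w\xi\|+\sup\nolimits_T|\xi|\big).\tag{7}$$

*Proof.* Let $\chi$ be a cutoff on a ball of radius $\kappa\rho$. By Lemma 2 and (6),
$$\sup|\chi\xi|\le C_\kappa\|\xi\|_1+C\kappa^\alpha\|dw\|\sup|\chi\xi|.$$
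Decrease $\kappa$ to absorb the last term.

For (7), use a partition of unity. On the necks, apply Lemma 6 and absorb the error in (6). On $T$, apply Lemma 2. The remaining errors are at most $C\sup_T|\xi|$. ∎

Pointwise, $\mathcal F_w(\xi)=A(\xi)\nabla\xi+B(\xi)dw$. The coefficients $A,B$ and their $\xi$-derivatives are bounded independently of $\delta$, because the connection does not depend on $\delta$ and $J$ is never differentiated in $t$. So in a controlled family, for uniformly small sections, the remainder $\mathcal Q(\xi)=\mathcal F_w(\xi)-\mathcal F_w(0)-D_w\xi$ satisfies
$$\|\mathcal Q(\xi)-\mathcal Q(\hat\xi)\|\le C(\|\xi\|_1+\|\hat\xi\|_1)\|\xi-\hat\xi\|_1,\qquad\|\mathcal Q(\xi)\|\le C\sup|\xi|\,\|\xi\|_1.\tag{8}$$

### The index

**Proposition 8.** *Let $w$ be a smooth quilt of positive width on $\mathbb H$ or $S$. Suppose it converges to corners or generators on its ends and $\|dw\|<\infty$. Then $D_w$ is Fredholm. If such quilts $w^\nu$ converge to a configuration, then for large $\nu$,*
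$$\operatorname{ind}D_{w^\nu}=\sum_\gamma\operatorname{ind}D_{w_\gamma}.$$

*Proof.* A *frame* is a symplectic trivialization of $v^*TN$ off the collars and of $w^*TP$ on them, with two properties. Along $t=\delta$, the space $TW$ is $\mathbb R^m\times\mathbb C^n$ and $d\pi$ is its projection to $\mathbb C^n$. On the ends, the frame comes from the corner charts, up to the sign of one coordinate of $\mathbb C^m$.

The group $\mathcal G$ of symplectic matrices preserving the first condition retracts onto $O(m)$. Hence every trivialization of $v^*TN$ that is standard on the ends extends to a frame. This also holds when $\delta=0$.

*Fredholm property.* In a frame, $T\Lambda$ is a path of Lagrangians with split endpoints. The map $\lambda\mapsto i\mathbb R^m\times\lambda$ between Lagrangian Grassmannians is onto on $\pi_1$. So we can change the frame on a compact part of the collar, keeping it fixed near $t=\delta$, to arrange that $T\Lambda=i\mathbb R^m\times\lambda(s)$.

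Keep these boundary conditions, deform $J$ geodesically to $i$, and scale the zeroth-order term to zero. An estimate (7) holds throughout the deformation. On the ends it follows from Lemma 6, since $J$ stays in $\mathcal K$. On the compact part it is the classical estimate, because the width is fixed and folding along $t=\delta$ gives a Lagrangian boundary condition. So this is a continuous path of semi-Fredholm operators.

The final operator is a direct sum. The collar summand is $\bar\partial$ on a strip with boundary conditions $i\mathbb R^m$ and $\mathbb R^m$. It is invertible, also with the polynomial weight $\rho^\alpha$, because its Green's kernel decays exponentially. The other summand is an ordinary Cauchy–Riemann operator $D^\flat_w$ with boundary condition $\lambda$ and transverse ends. Thus $D_w$ is Fredholm and $\operatorname{ind}D_w=\operatorname{ind}D_w^\flat$.

*Additivity.* Put $V=e^{i\pi/4}\mathbb R^n$. Let $\mu(w)$ be the Robbin–Salamon index [RS] of the path $T\Lambda$ relative to $\mathbb R^m\times V$, summed over the oriented boundary arcs. Since $\mathcal G$ preserves $\mathbb R^m\times V$, this number does not depend on how the trivialization of $v^*TN$ is extended to a frame.

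For $\delta>0$, it is the Maslov index of the boundary condition of $D_w^\flat$ relative to $V$. For $\delta=0$, Lemma 1 shows that it is the Maslov index of $TL$ relative to $V$. In that case put $D_w^\flat=D_w$.

Now build a frame for $w^\nu$ from frames of the components, using the corner charts on the necks. The signs can be matched arc by arc. On a neck, $T\Lambda$ is constant and transverse to $\mathbb R^m\times V$. Elsewhere the paths converge uniformly to those of the components. Hence $\mu(w^\nu)=\sum\mu(w_\gamma)$.

So $D^\flat_{w^\nu}$ has the same ends and Maslov index as the linear gluing of the operators $D^\flat_{w_\gamma}$. The claim follows from additivity for ordinary operators. ∎

### Transversality

Let $w$ be a figure eight. Then $D_w\partial_sw=0$ and $\|\partial_sw/\rho\|<\infty$. Applying (7) to cutoffs of $\partial_sw$ shows that $\|\partial_sw\|_1<\infty$. So a regular figure eight has $d\ge0$, and a regular rigid one has $\ker D_w=\mathbb R\,\partial_sw$.

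**Proposition 9.** *Fix $J_X$ and $J_N$. For generic $J_\tau$, every figure eight is regular. When this holds, figure eights modulo translation form a manifold of local dimension $d$ in the topology of uniform convergence.*

*Proof.* By the Sard–Smale theorem, it suffices to show that variations of $J_\tau$ with $0<\tau<\frac12$ span the cokernel.

On the collar, $w$ is a Floer strip in $P$ with distinct limits $a_\pm$. Consider the points $(s,t)$ at which $\partial_sw\ne0$ and $w(s,t)$ differs from $a_\pm$ and from $w(\hat s,t)$ for all $\hat s\neq s$. These are open and dense in the collar [FHS, Theorem 4.3 and §5]. That argument uses only the interior equation and the limits.

Suppose $\eta$ annihilates the image of $D_w$ and all the variations. As in [FHS], $\eta$ vanishes at all such points with $0<t<\frac12$ and $|s|$ large. By unique continuation it vanishes on the collar. On $\{t>\frac12\}$ the equation is split, so the $N$-component of $\eta$ solves an adjoint Cauchy–Riemann equation across $t=1$. Hence $\eta=0$ everywhere.

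If figure eights $\exp_w\xi$ tend uniformly to $w$, then (7) and (8) give $\|\xi\|_1\to0$. So the implicit function theorem describes a full uniform neighbourhood of $w$. Translation acts freely and properly because the energy is finite and nonzero. A hypersurface condition at a point where $\partial_sw\neq0$ gives a local slice. ∎

Together with the classical input, this proves that regular $\mathbf J$ exist.

## 6. Gluing

A *rigid configuration* $\mathbf c=(v;w_1,\dots,w_k)$ consists of a regular rigid disc or punctured strip $v$, with a regular rigid figure eight $w_j$ at each puncture $z_j$. Let $G$ be the reparametrization group of $v$. Then $\operatorname{ind}D_v=\dim G-k$.

Choose an interior point $\zeta$ with $dv(\zeta)\ne0$. Choose $h:N\to\mathbb R^{\dim G}$ such that $h(v(\zeta))=0$ and $g\mapsto h(v(g\zeta))$ is a local diffeomorphism at the identity. Similarly, choose $\zeta_j$ in the open collar and $h_j:P\to\mathbb R$ with $h_j(w_j(\zeta_j))=0$ and $dh_j(\partial_sw_j(\zeta_j))\ne0$.

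A sequence converging to $\mathbf c$ is *normalized* if its affine maps for the root are the identity and $h(w^\nu(\zeta))=0$. Any holomorphic sequence converging to $\mathbf c$ can be normalized by elements of $G$. For a disc root this rescales the widths, so that they tend to zero.

**Theorem 10.** *For small $\delta>0$ there are holomorphic $\delta$-quilts $w_\delta$ on the unpunctured domain of $v$ such that:*

* (a) *$w_\delta$ is normalized and converges to $\mathbf c$ as $\delta\to0$;*
* (b) *$D_{w_\delta}$ is onto and has index $\dim G$;*
* (c) *every normalized sequence of holomorphic $\delta^\nu$-quilts converging to $\mathbf c$ equals $w_{\delta^\nu}$ for large $\nu$.*

*Proof.* **Step 1: pregluing.** On each end of each component, multiply the chart expression by a cutoff with derivative $O(1/\rho)$. This preserves the boundary conditions, since they are linear. We obtain quilts $v^R$ and $w_j^R$ that are constant far out on their ends, where the cutoffs move to infinity as $R\to\infty$. The chart expressions have finite $\|\cdot\|_1$-norm, so the Cauchy–Riemann errors tend to zero in $\|\cdot\|$.

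Choose a smooth $\theta$ with $0\le\theta(\tau)\le\tau$, equal to $0$ near $[0,1]$ and to $\tau$ for $\tau\ge2$. Turn $v^R$ into a $\delta$-quilt by using its boundary lift, constant in $t$, on the collar, and $v^R(s,\delta\theta(t/\delta))$ elsewhere. For fixed $R$ the new error is bounded and is supported on a set of area $O(\delta)$. Its norm is therefore $O_R(\delta^{1/p})$.

Near $z_j$, insert $w_j^R\circ g_j^{-1}$. Here $g_j(z)=z_j\pm\delta z$, with the minus sign on the upper boundary. For small $\delta$ the pieces agree on their overlaps, where both equal the corner.

Let $R=R(\delta)\to\infty$ slowly, and call the result $\tilde w_\delta$. Give it the scale function $\delta+\rho_v$, where $\rho_v$ is that of $v$. Near $z_j$ this is the rescaled scale function of $w_j$.

The family $\tilde w_\delta$ is controlled, it converges to $\mathbf c$, and its error tends to zero. Lemma 7 applies with $T$ the union of the images of fixed large compact parts of the components.

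**Step 2: the equation.** Choose bump functions $\beta_j$, equal to $1$ near $z_j$, with disjoint compact supports missing $\zeta$. For small $\sigma\in\mathbb R^k$ put
$$\psi_\sigma(z)=z+\sum_j\sigma_j\beta_j(z).$$
This diffeomorphism preserves $t$, and hence preserves the collars.

For $\hat w=\exp_{\tilde w_\delta}\xi$, define
$$\mathcal F(\sigma,\xi)=\Big(d\hat w(\psi_\sigma^*\partial_s)+J\,d\hat w(\psi_\sigma^*\partial_t),\ \ h(\hat w(\zeta)),\ \ \big(h_j(\hat w(g_j\zeta_j))\big)_j\Big),$$
with the first entry parallel transported to $\tilde w_\delta$. That entry vanishes exactly when $\hat w\circ\psi_\sigma^{-1}$ is holomorphic.

We have $\mathcal F(0)\to0$. The estimates (8) hold for $\mathcal F$, with $|\sigma|$ added to both $\|\xi\|_1$ and $\sup|\xi|$. By Proposition 8, $\operatorname{ind}D_{\tilde w_\delta}=\dim G$. We have added $k$ variables and $k+\dim G$ conditions, so $d\mathcal F(0)$ has index zero.

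**Step 3: uniform invertibility.** Suppose that $\delta^\nu\to0$, $|\sigma^\nu|+\|\xi^\nu\|_1=1$ and $d\mathcal F(0)(\sigma^\nu,\xi^\nu)\to0$. By Lemmas 2 and 7, the $\xi^\nu$ are uniformly bounded and uniformly Hölder on compact parts of each component. Pass to a subsequence converging there. The limits have finite $\|\cdot\|_1$-norm by lower semicontinuity.

On $w_j$, the limit lies in $\ker D_{w_j}=\mathbb R\,\partial_sw_j$. It is annihilated by $dh_j$ at $\zeta_j$, so it is zero.

On the root, the chart components $\xi'$ are $O((\delta^\nu)^\alpha)$ and the components $\xi''$ have real boundary values. So the limit $\xi$ is tangent to the immersed Lagrangians along the boundary. The pair $(\sigma,\xi)$ solves the linearized equation of $v$ with moving punctures. As $v$ is regular and rigid, this pair is tangent to the $G$-orbit. The condition on $h$ forces it to vanish.

Thus $\sigma^\nu\to0$ and $\sup_T|\xi^\nu|\to0$. Hence also $D_{\tilde w}\xi^\nu\to0$. This contradicts (7). Since its index is zero, $d\mathcal F(0)$ is invertible for small $\delta$, with uniformly bounded inverse.

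**Step 4: existence.** By (8) and the contraction principle, $\mathcal F$ has a unique zero in a ball of fixed radius. Its norm is at most $C\|\mathcal F(0)\|$. Put $w_\delta=\hat w\circ\psi_\sigma^{-1}$ at this zero. This proves (a).

The derivative of $\mathcal F$ at the zero is still onto. Its $\sigma$-derivatives correspond to $-D_{w_\delta}\big((\beta_j\circ\psi_\sigma^{-1})\partial_sw_\delta\big)$, so they lie in the image of $D_{w_\delta}$. This and Proposition 8 prove (b).

**Step 5: uniqueness.** Let $w^\nu$ be as in (c). Convergence to $w_j$ is smooth near $\zeta_j$. So we can shift the centre of the $j$-th rescaling by $o(\delta^\nu)$ to satisfy the condition on $h_j$. Write the new centre as $z_j+\sigma_j^\nu$.

Now $w^\nu\circ\psi_{\sigma^\nu}$ and $\tilde w_{\delta^\nu}$ converge to $\mathbf c$ with the same affine maps. Their uniform distance therefore tends to zero. So $w^\nu$ gives a zero $(\sigma^\nu,\xi^\nu)$ of $\mathcal F$ with $|\sigma^\nu|+\sup|\xi^\nu|\to0$.

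The norm $\|\xi^\nu\|_1$ is finite by the remark after Lemma 6. Step 3 and the second inequality in (8) give
$$|\sigma^\nu|+\|\xi^\nu\|_1\le C\|\mathcal F(0)\|+o(1)\big(|\sigma^\nu|+\|\xi^\nu\|_1\big).$$
Hence this zero eventually lies in the ball of Step 4. ∎

Sections 5 and 6 use only the convergence of quilts to corners and generators. They do not use exactness.

## 7. Proof of Theorem A

Fix a regular $\mathbf J$. Every component of every configuration then has $d\ge0$.

Suppose a sequence of index $I$ converges to a configuration with $c$ discs. Each puncture carries exactly one disc or figure eight. Proposition 8 therefore gives
$$\sum_\gamma d(w_\gamma)=\begin{cases}I-1-c&\text{for figure eights},\\ I-r-c&\text{for strips whose limit has $r\geq1$ punctured strips}.\end{cases}\tag{9}$$

**Part 1.** For rigid figure eights, (9) forces $c=0$. So the limit is a single figure eight, and the convergence is uniform modulo translation. The rigid figure eights thus form a compact zero-dimensional manifold. Proposition 9 gives the rest.

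There are now finitely many rigid configurations. Fix one representative of each component, and one slice for it.

We will use the following fact about *uniqueness of limits*. If a holomorphic sequence converges to two rigid configurations, then they coincide, and the two sequences of root maps differ by elements of $G$ tending to the identity.

To see this, work in root coordinates. A fixed large half-disc or rectangle contains nearly all the energy. Since the root is nonconstant, half-discs or rectangles with this property can neither shrink to a point nor escape to infinity. So the comparison maps stay in a compact subset of $G$. Any limit of them identifies the two roots, and is the identity because the root has trivial stabilizer. The same argument at each puncture identifies the figure eights.

**Part 3.** By (9), a sequence of $\delta^\nu$-strips with $\delta^\nu\to0$ cannot have index at most $0$. If its index is $1$, then $r=1$, $c=0$ and all components are rigid. So by Theorems 5 and 10(c), for small $\delta$ every rigid $\delta$-strip is a translate of $w_\delta$ for some rigid configuration.

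Conversely, each such $w_\delta$ is a regular rigid $\delta$-strip by Theorem 10(b). Distinct configurations give distinct strips for small $\delta$, by uniqueness of limits. This is the required bijection, and counting gives $\partial_\delta=\partial^{\,b,b'}$.

**Part 2.** Let $\mathcal M$ be the one-manifold of index-two figure eights with output $a$, modulo translation. By Theorem 5 and (9), every sequence in $\mathcal M$ has a subsequence converging either in $\mathcal M$ or to a rigid configuration $\mathbf c$ whose root is a disc with output $a$. For each such $\mathbf c$ define
$$\gamma_{\mathbf c}:(0,\delta_0)\to\mathcal M,\qquad \gamma_{\mathbf c}(\delta)=[\,z\mapsto w_\delta(\delta z)\,].$$

For small $\delta_0$ these maps are injective and have disjoint images. Indeed, suppose coincidences occur along a sequence with $\delta\to0$. By uniqueness of limits, they involve the same $\mathbf c$ and elements of $G$ tending to the identity. The slice condition then forces these elements to equal the identity.

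Next, a figure eight near $\gamma_{\mathbf c}(\delta)$ has a representative near $w_\delta$ that satisfies the condition on $h$. The width $\delta'$ of this representative depends continuously on the figure eight. If $\delta_0$ is small and the figure eight is close enough to $\gamma_{\mathbf c}(\delta)$, the representative is $w_{\delta'}$. Otherwise a diagonal sequence would contradict Theorem 10(c).

So the image of $\gamma_{\mathbf c}$ is open, and $\gamma_{\mathbf c}^{-1}$ is a continuous bijection from a one-manifold to an interval. It is therefore a homeomorphism.

Remove the open arcs $\gamma_{\mathbf c}((0,\delta_0/2))$ from $\mathcal M$. By Theorems 5 and 10(c), what remains is compact. It is a one-manifold with exactly one boundary point, $\gamma_{\mathbf c}(\delta_0/2)$, for each $\mathbf c$. Hence the number of configurations $\mathbf c$ is even. Modulo 2, that number is
$$\sum_{k\ge0}\ \sum_{a_1,\dots,a_k}n(a;a_1,\dots,a_k)\,b(a_1)\cdots b(a_k).\qquad∎$$
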